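\documentclass[a4paper, 10pt]{article}

\usepackage{amsmath, amssymb, amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{step}{Step}
\theoremstyle{definition}
\newtheorem{df}[thm]{Definition}
\newtheorem{expl}[thm]{Example}
\numberwithin{equation}{section}

\newcommand{\bC}{\mathbb{C}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\bQ}{\mathbb{Q}}
\newcommand{\bR}{\mathbb{R}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\bCx}{\bC^\times}
\newcommand{\frakX}{\mathfrak{X}}
\newcommand{\frakL}{\mathfrak{L}}
\newcommand{\frakm}{\mathfrak{m}}
\newcommand{\frakv}{\mathfrak{v}}
\newcommand{\scG}{\mathcal{G}}
\newcommand{\scH}{\mathcal{H}}
\newcommand{\scL}{\mathcal{L}}
\newcommand{\scN}{\mathcal{N}}
\newcommand{\scMbar}{\overline{\mathcal{M}}}
\newcommand{\omegatilde}{\widetilde{\omega}}
\newcommand{\Int}{\operatorname{Int}}
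\newcommand{\ev}{\operatorname{ev}}

\title{Non-displaceable Lagrangian tori in toric degenerations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
We prove that the integrable system attached to any degeneration
of a polarized projective manifold to a normal toric variety
has a non-displaceable Lagrangian torus fiber.
No condition is imposed on the first Chern class
or on the singularities of the toric variety.
As an application, every smooth projective spherical variety
contains a non-displaceable Lagrangian torus for every K\"ahler form.
\end{abstract}

\section{Introduction}

The moment map of a projective toric manifold has two basic properties:
\begin{itemize}
 \item it is a completely integrable system, and
 \item one of its Lagrangian torus fibers cannot be displaced
       by any Hamiltonian diffeomorphism \cite[Theorem 1.5]{FOOO_I}.
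\end{itemize}
Nishinou, Nohara and Ueda \cite{NNU1} carried this picture over
to flag manifolds of type $A$,
by connecting the Gelfand-Cetlin system
to the moment map of a singular toric variety.
Harada and Kaveh \cite{HK} later extended the first property
to arbitrary toric degenerations.
In this paper we extend the second property
to all degenerations with normal central fiber.

\begin{df} \label{df:degeneration}
Let $X$ be a projective manifold of dimension $n \ge 1$
with a K\"ahler form $\omega$.
A {\em normal toric degeneration} of $(X, \omega)$ consists of
a flat projective morphism $f : \frakX \to B$ to a smooth algebraic curve,
points $0, 1 \in B$, and a form
$\omegatilde = \sum_k r_k \iota_k^* \omega_{\mathrm{FS}}$,
where $r_k$ are finitely many positive real numbers and
$(\iota_k, f) : \frakX \to \bP^{N_k} \times B$ are closed embeddings,
such that
\begin{itemize}
 \item $f$ is smooth over $B \setminus \{0\}$, and
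       $(f^{-1}(1), \omegatilde)$ is isomorphic to $(X, \omega)$,
 \item the scheme $X_0 = f^{-1}(0)$ is a normal toric variety, and
 \item each $\iota_k|_{X_0}$ is equivariant
       for a diagonal action of the torus on $\bP^{N_k}$.
\end{itemize}
\end{df}

Let $\Phi_0 : X_0 \to \Delta \subset \bR^n$ be the moment map.
Fix an algebraic local coordinate $t$ at $0 \in B$,
and an embedded path from $0$ to $1$ which starts along the positive $t$-axis.
For $u \in \Int \Delta$, symplectic parallel transport along this path,
that is, the gradient-Hamiltonian flow,
takes $\Phi_0^{-1}(u)$ to a Lagrangian torus $L(u) \subset X$.
These tori are the regular fibers of the integrable systems in \cite{NNU2, HK}.
Our main theorem is the following:

\begin{thm} \label{th:main}
For any normal toric degeneration of $(X, \omega)$,
there is a point $u \in \Int \Delta$ such that
$\psi(L(u))$ meets $L(u)$ for every Hamiltonian diffeomorphism $\psi$ of $X$.
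If the intersection is transversal, then it has at least $2^n$ points.

If the $r_k$ are rational, then $L(u)$ can moreover be chosen to carry
a rank one local system $\rho$ and a weak bounding cochain $b$ with
$$
 HF((L(u), \rho, b), (L(u), \rho, b); \Lambda_0) \cong H^*(L(u); \Lambda_0),
$$
and it is heavy in the sense of Entov and Polterovich.
\end{thm}

\begin{cor} \label{cr:examples}
Each of the following contains a Lagrangian torus
with the intersection properties in Theorem \ref{th:main}:
\begin{enumerate}
 \item a smooth projective spherical variety with any K\"ahler form,
 \item a smooth Schubert variety in $G/B$
       with any K\"ahler form in a rational class,
 \item a smooth GIT quotient of a polarized spherical $G$-variety
       by a torus in $G$, with the induced polarization.
\end{enumerate}
\end{cor}

The first item includes all coadjoint orbits of compact Lie groups
and all wonderful varieties,
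and the third includes smooth weight varieties and polygon spaces.

The closest earlier result is in \cite{NNU2},
where $X$ and $X_0$ are Fano and $X_0$ has a small resolution.
Under these assumptions the disks of Maslov index two
stay away from the singular locus,
and the potential function has one term for each facet of $\Delta$.
The same hypothesis underlies Castronovo's work on Grassmannians \cite{Cas}.
Beyond it, particular degenerations have been treated by direct computation,
for instance that of the quadric surface in \cite{FOOO_S2}.
Galkin and Mikhalkin \cite{GM} have studied the Newton polytope
of the potential function of the monotone fiber in Fano degenerations.

There are two difficulties in general.
First, disks may run into the singularities of $X_0$.
They cannot be classified,
and they contribute to the {\em leading} terms of the potential function.
Second, if $X$ is not Fano,
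there may be stable disks of non-positive Maslov index.
The torus action which makes toric fibers weakly unobstructed
does not exist on $X$,
so it is not clear that Floer cohomology is defined at all.

The first difficulty is resolved by the following theorem.
The area of a class $\beta \in H_2(X, L(u))$
is an affine function $\ell_\beta$ of $u$,
whose slope is $\partial \beta \in \bZ^n$.
If $M$ is a monoid of affine functions,
we call a non-constant element of $M$ an {\em atom}
if it is not the sum of two non-zero elements of $M$.

\begin{thm} \label{th:positivity}
Assume that the $r_k$ are rational,
and multiply $\omegatilde$ by a suitable positive integer.
Then there is a finitely generated monoid $M$
of integral affine functions which are non-negative on $\Delta$,
containing $1$ and the defining functions of the facets,
with the following property.
For any $u \in \Int \Delta$ and $E > 0$,
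there is an $\omega$-tame complex structure $J$ on $X$ such that
\begin{enumerate}
 \item $\ell_\beta \in M$ for the class $\beta$ of any $J$-holomorphic disk
       on $L(u)$ of area at most $E$, and
 \item for any atom $\ell$, the moduli space $\scMbar_1(\ell)$
       of stable disks with one boundary marked point and $\ell_\beta = \ell$
       consists of smooth Fredholm regular disks of Maslov index two, and
       $\ev : \scMbar_1(\ell) \to L(u)$
       is an orientation-preserving covering of degree $n_\ell \ge 1$.
\end{enumerate}
\end{thm}

To prove this, we put the torus in a position which is generic
in the sense of real algebraic geometry.
Differentiating a disk with respect to this position
gives holomorphic vector fields along it
which are almost constant on the boundary,
whatever the disk does near the singularities.
The model for this argument is the use of generic points of a skeleton
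in the non-archimedean curve counts of Keel and Yu \cite{KY},
and the bound on the Maslov index is a form of Mori's bend-and-break.

Given positivity, the point $u$ is found by an iterated maximization,
as in Fukaya, Oh, Ohta and Ono \cite{FOOO_I} and Judd and Rietsch \cite{JR}.
The second difficulty is then resolved by an iteration which
removes the obstruction and the Floer differential at the same time.
It rests on the relation between the Hessian of the potential function
and Clifford algebras, which goes back to Cho \cite{Cho2}.
We use the general Floer theory of \cite{FOOO, Fu} as a black box,
in the form stated in Section \ref{sc:potential}.
We do not compute the higher order terms of the potential function.

The paper is organized as follows.
In Section \ref{sc:model}, we replace $L(u)$ by a semialgebraic torus.
Section \ref{sc:semialgebraic} introduces semialgebraic families of disks,
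and Section \ref{sc:monoid} defines the monoid $M$.
Theorem \ref{th:positivity} is proved in Section \ref{sc:atoms}.
In Section \ref{sc:potential}, we solve the leading term equations,
and in Section \ref{sc:non-displaceable}, we prove Theorem \ref{th:main}.
Section \ref{sc:examples} contains examples
and the proof of Corollary \ref{cr:examples}.

\section{Toric degenerations and relative classes} \label{sc:model}

We assume that the $r_k$ are rational
until the last paragraph of Section \ref{sc:non-displaceable}.
Multiplying $\omegatilde$ by a large integer,
translating $\Delta$ and shrinking $B$,
we may assume the following:
\begin{itemize}
 \item $\omegatilde$ represents $c_1(\frakL)$
       for a line bundle $\frakL$ on $\frakX$,
 \item $\Delta$ is the lattice polytope of $\frakL|_{X_0}$,
       and $A = \Delta \cap \bZ^n$ contains $0$
       and the standard basis $e_1, \dots, e_n$, and
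 \item the monomial basis of $H^0(X_0, \frakL)$ extends to sections
       $(s_m)_{m \in A}$ of $\frakL$
       which embed $\frakX$ in $\bP^{|A|-1} \times B$.
\end{itemize}
Let $O = (\bCx)^n$ be the open orbit of $X_0$,
and let $\ell_1, \dots, \ell_q \ge 0$ be the affine functions
defining the facets of $\Delta$,
with primitive slopes $v_1, \dots, v_q \in \bZ^n$.

For $\beta \in H_2(\frakX, O)$ and $m \in A$,
let $\ell_\beta(m)$ be the Chern number of $\frakL$ on $\beta$
relative to the trivialization $s_m$ on $O$.
Since $s_m / s_0$ restricts to the character $m$ on $O$, we have
$\ell_\beta(m) = \ell_\beta(0) + \langle \partial \beta, m \rangle$.
Thus $\ell_\beta$ extends to an integral affine function on $\bR^n$.

\begin{lem} \label{lm:area}
If $\beta$ is represented by a chain with boundary on $\Phi_0^{-1}(u)$,
then its $\omegatilde$-area is $\ell_\beta(u)$.
\end{lem}

\begin{proof}
Both sides are additive and they agree on $H_2(\frakX)$.
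For $c \in \Phi_0^{-1}(u)$, both are equal to $\ell_j(u)$ on the disk
\begin{equation} \label{eq:facet_disk}
 \zeta \mapsto \zeta^{v_j} \cdot c \in X_0, \qquad |\zeta| \le 1.
\end{equation}
These classes span $H_2(\frakX, O; \bQ)$, since the $v_j$ span $\bQ^n$.
\end{proof}

Put $z_i = s_{e_i} / s_0$.
The map $(z, t)$ is a local biholomorphism along $O$,
and $z|_O$ is the identity.
For $c \in (0,1)^n$ put $\epsilon_c = (c_1 \cdots c_n)^2$ and
$$
 V_c = \{ z \in (\bCx)^n \mid \epsilon_c < |z_i| < \epsilon_c^{-1} \}.
$$
If $t \ge 0$ is small enough in terms of $c$,
then $z$ has a holomorphic local inverse $\sigma_t : V_c \to X_t$
close to $\sigma_0 = \mathrm{id}$,
and no $s_m$ vanishes on its image.
The map $(t, w) \mapsto \sigma_t(w)$ is semialgebraic,
because $\sigma_t(w)$ is the point of $X_t \cap z^{-1}(w)$ nearest to $w \in O$.
We write $p = (c, t)$ and
$$
 U_p = \sigma_t(V_c), \qquad
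 L_p = \sigma_t(\{ |z_1| = c_1, \dots, |z_n| = c_n \}).
$$
The maps $\sigma_{t'}$ for $0 \le t' \le t$ give a homomorphism
$H_2(X_t, U_p) \to H_2(\frakX, O)$,
so that $\ell_\beta$ is defined for $\beta \in H_2(X_t, U_p)$.

\begin{lem} \label{lm:model}
Fix $u \in \Int \Delta$ and $c$.
For all sufficiently small $t > 0$, there is a symplectic form $\omega'$
on $X_t$ taming the complex structure such that
$(X_t, \omega', L_p)$ is symplectomorphic to $(X, \omega, L(u))$, and
$\omega'(\beta) = \ell_\beta(u)$ for all $\beta \in H_2(X_t, L_p)$.
\end{lem}

\begin{proof}
Compose the embedding $(s_m)_m$ with the diagonal action of an element of $O$,
and let $\omegatilde'$ be the pull-back of $\omega_{\mathrm{FS}}$.
We can choose this element so that $\{ |z_i| = c_i \} \subset X_0$
is the fiber over $u$ of the moment map of $\omegatilde'$.
For each form $(1-s) \omegatilde + s \omegatilde'$, $0 \le s \le 1$,
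transport the fiber over $u$ to $X_t$.
Parallel transport sweeps out an isotropic submanifold,
so Lemma \ref{lm:area} shows that the relative periods
of the resulting Lagrangian tori are $\ell_\beta(u)$ for all $s$.
By Moser's theorem for pairs,
the pairs for $s = 0$ and $s = 1$ are symplectomorphic.
The first is identified with $(X, L(u))$ by parallel transport.

As $t \to 0$, the torus for $s = 1$ and $L_p$
converge smoothly to the same orbit in $O$.
They are therefore related by a diffeomorphism of $X_t$,
supported in a fixed neighborhood of this orbit
and converging smoothly to the identity.
Take $\omega'$ to be the pull-back of $\omegatilde'|_{X_t}$
by this diffeomorphism.
(This last step is Fukaya's trick \cite[\S 13]{Fu}.)
\end{proof}

Thus we are free to choose $c$, independently of $u$.

\section{Semialgebraic families of holomorphic disks} \label{sc:semialgebraic}

We refer to \cite{vdD} for the standard facts on semialgebraic sets used below.

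\begin{df}
A statement about $p = (c_1, \dots, c_n, t)$ holds {\em eventually}
if it holds whenever $c_1 > 0$ is small enough,
$c_2 > 0$ is small enough in terms of $c_1$, and so on,
and finally $t > 0$ is small enough in terms of $c$.
\end{df}

This defines a filter,
and all limits of functions of $p$ are taken along it.

\begin{lem} \label{lm:generic}
For any semialgebraic statement about $p$,
either it or its negation holds eventually.
A bounded semialgebraic function $h(p)$ has a limit,
is eventually smooth, and satisfies
$$
 c_j \frac{\partial h}{\partial c_j} \to 0, \qquad j = 1, \dots, n.
$$
\end{lem}

\begin{proof}
A Laurent monomial in $p$ tends to zero
if its last non-zero exponent is positive.
Hence a non-zero real polynomial is one of its terms times $1 + o(1)$.
Its sign is eventually constant, and for any fixed $R$
it eventually stays the same when $c_j$ is multiplied by any number in $[1, R]$.
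It follows that a semialgebraic statement is eventually true or eventually false,
and that it is so along the whole of these segments.

This gives the existence of the limit.
The function $h$ is smooth outside the zero set of a non-zero polynomial.
For the last claim we may assume that $h$ is real.
If the claim fails, then $\pm c_j \partial h / \partial c_j \ge \epsilon$
eventually, for some $\epsilon > 0$ and a fixed sign.
Integration along a segment gives $\epsilon \log R \le 2 \sup |h|$
for every $R$, which is absurd.
\end{proof}

By a {\em disk} we mean a map $\varphi : D^2 \to X_t$,
holomorphic near the closed unit disk $D^2$,
with $\varphi(\partial D^2) \subset U_p$.
We write $\ell_\varphi$ for the affine function of its class.
Let $P_m$ be the monic polynomial whose roots are the zeros of
$s_m \circ \varphi$, counted with multiplicity.
It has degree $\ell_\varphi(m)$, so $\ell_\varphi \ge 0$ on $\Delta$.
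The roots of $\prod_m P_m$ are called the {\em roots} of $\varphi$.
We can write
\begin{equation} \label{eq:factorization}
 z_i \circ \varphi = c_i \, g_i \, \frac{P_{e_i}}{P_0},
 \qquad
 \varphi = [\, h_m P_m \,]_{m \in A}, \qquad h_0 = 1,
\end{equation}
where $g_i$ and $h_m$ are holomorphic and nowhere zero on $D^2$.
The $P_m$ have no common root.
Note that $g = (g_i)_i$ and the $P_m$ determine
$\varphi|_{\partial D^2}$ through $\sigma_t$,
and then determine $h_m$ by Cauchy's formula.

We call $\varphi$ {\em rational} if the $g_i$ are rational functions.
A disk with boundary on $L_p$ is rational.
Indeed, put $P^* = \prod (1 - \overline{\alpha} \zeta)$
for $P = \prod (\zeta - \alpha)$.
Since $|P| = |P^*|$ on $\partial D^2$,
the boundary of a disk lies on $L_p$ if and only if
\begin{equation} \label{eq:Blaschke}
 g_i = a_i P_0^* / P_{e_i}^*, \qquad |a_i| = 1, \qquad i = 1, \dots, n.
\end{equation}

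\begin{lem} \label{lm:semialgebraic}
Fix $\ell$ and a bound for the degree of $g$.
The data $(p, g, (P_m)_m)$ of rational disks with $\ell_\varphi = \ell$
form a semialgebraic set,
and $\varphi(\zeta)$ is a semialgebraic function of these data and $\zeta$.
\end{lem}

\begin{proof}
Let $Z = (c_i g_i P_{e_i} / P_0)_i$ be a candidate for $z \circ \varphi$,
with $Z(\partial D^2) \subset V_c$.
Let $X_t^\circ \subset X_t$ be the locus
where no $s_m$ vanishes and $z$ is \'etale.
Let $\Gamma$ be the connected component of
$\{ (\zeta, y) \in D^2 \times X_t^\circ \mid z(y) = Z(\zeta) \}$
containing the graph of $\sigma_t \circ Z|_{\partial D^2}$.
It is a piece of an algebraic curve \'etale over the $\zeta$-line,
so $\Gamma \to D^2$ is a finite covering outside a finite set.

If $\varphi$ exists, then $\Gamma$ is its graph
over the cofinite set $\varphi^{-1}(X_t^\circ)$.
Conversely, if $\Gamma \to D^2$ is injective,
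then the closure of $\Gamma$ is the graph of a disk, since $X_t$ is projective.
By Hardt's triviality theorem,
the sets $\Gamma$ form a semialgebraic family.
Finally, $P_m$ is characterized by the semialgebraic condition that
$\| s_m \circ \varphi \| / |P_m|$ and its inverse are bounded on $D^2$,
where $\| \cdot \|$ is the Fubini-Study norm.
\end{proof}

A {\em family} will mean a rational disk $\varphi_p$, defined eventually,
whose data are semialgebraic functions of $p$,
with constant $\ell_\varphi$ and with $g$ of bounded degree.
Semialgebraic choice and Lemma \ref{lm:generic} give the following:

\begin{lem} \label{lm:choice}
Let $\scN_p$ be the fibers of a semialgebraic set of rational disks.
Either $\scN_p$ is eventually empty,
or there is a family $\varphi_p \in \scN_p$.
If a semialgebraic property holds eventually for every such family,
then it eventually holds for all elements of $\scN_p$ at once.
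\end{lem}

The second statement is the first one
applied to the disks which violate the property.

\section{The monoid of disk classes} \label{sc:monoid}

\begin{df}
A family is {\em bounded} if its roots converge to points of the open unit disk,
and each $g_i$ is a quotient of polynomials with semialgebraic coefficients
which converge to polynomials without zeros on $D^2$.
It is {\em elementary} if, in addition,
$\ell_\varphi \ne 0$ and all the roots converge to $0$.
We define $M$ as the monoid generated by the constant $1$
and the functions $\ell_\varphi$ of elementary families.
\end{df}

We will use the following observation.
Let $Y \subset D^2$ be a connected set which contains $\partial D^2$
and no root of $\varphi$. Then
\begin{equation} \label{eq:lifting}
 z(\varphi(Y)) \subset V_c
 \quad \text{implies} \quad
 \varphi(Y) \subset U_p,
\end{equation}
because the set where $\varphi = \sigma_t \circ z \circ \varphi$
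is open and closed in $Y$.
The hypothesis holds eventually if the functions $|z_i \circ \varphi| / c_i$
are bounded on $Y$, above and below, by positive constants independent of $p$.

\begin{lem} \label{lm:cut}
If the roots of a bounded family have $k$ distinct limits,
then $\ell_\varphi$ is a sum of $k$ non-zero elements of $M$.
\end{lem}

\begin{proof}
Take disjoint disks of a small fixed radius $r$
around the limits $\alpha_1, \dots, \alpha_k$.
By \eqref{eq:factorization} and \eqref{eq:lifting},
the complement of their interiors is eventually mapped into $U_p$.
Hence each $\varphi(\alpha_j + r \zeta)$ is an elementary family.
Their affine functions add up to $\ell_\varphi$,
since $\ell_\varphi(m)$ counts the zeros of $s_m \circ \varphi$.
\end{proof}

\begin{lem} \label{lm:cut_Blaschke}
A family with boundary on $L_p$ satisfies $\ell_\varphi \in M$.
If $\ell_\varphi$ is an atom and $0$ is a root,
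then the family is elementary and $g$ converges to a constant.
\end{lem}

\begin{proof}
Consider the M\"obius invariant metric
$d(\zeta, \alpha) = |\zeta - \alpha| / |1 - \overline{\alpha} \zeta|$.
By \eqref{eq:Blaschke}, $|z_i \circ \varphi(\zeta)| / c_i$
is a quotient of products of the distances from $\zeta$ to roots.
Divide the roots into clusters,
two roots being in the same cluster if their distance tends to zero.
Choose a root $\alpha_j(p)$ in each cluster.
Fix $0 < r < 1/4$ so that $4r$ is smaller than
the limit of the distance between any two of the $\alpha_j$.

Outside the $d$-disks of radius $r$ around the $\alpha_j$,
the distances to the roots eventually lie in $[r/2, 1]$,
so this region is mapped into $U_p$ by \eqref{eq:lifting}.
If we move $\alpha_j$ to $0$ by a M\"obius transformation,
then each root either tends to $0$ or eventually has modulus at least $3r$,
and \eqref{eq:Blaschke} shows that $\varphi(r \zeta)$ is elementary.
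Hence $\ell_\varphi$ is a sum of non-zero elements of $M$, one for each cluster.

If $\ell_\varphi$ is an atom, then there is only one cluster.
If $0$ is a root, then all the roots tend to $0$, and $P_m^* \to 1$.
\end{proof}

\begin{lem} \label{lm:facets}
The functions $\ell_1, \dots, \ell_q$ are atoms of $M$,
and $M$ is finitely generated.
\end{lem}

\begin{proof}
Since $X_0$ is normal, the disk \eqref{eq:facet_disk} is the standard disk
in a smooth chart $\bC \times (\bCx)^{n-1} \subset X_0$,
along which $f$ is a submersion.
It is Fredholm regular, so for each $c$ and all small $t$
it deforms to a disk in $X_t$ with boundary on $L_p$.
Lemmas \ref{lm:choice} and \ref{lm:cut_Blaschke} give $\ell_j \in M$.
A summand of $\ell_j$ vanishes on the $j$-th facet,
and is therefore an integer multiple of $\ell_j$.
Hence $\ell_j$ is an atom.

The $\ell_j$ generate the cone of affine functions
which are non-negative on $\Delta$.
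The lattice points of this cone form a finitely generated module
over the monoid generated by the $\ell_j$,
and $M$ is a submodule.
It is finitely generated by Dickson's lemma.
\end{proof}

In particular there are finitely many atoms,
and every element of $M$ is a sum of atoms and a non-negative integer.

\section{Holomorphic disks in indecomposable classes} \label{sc:atoms}

The form $\theta = (dz_1/z_1, \dots, dz_n/z_n)$ trivializes $TX_t$ on $U_p$,
and identifies $TL_p$ with $\sqrt{-1} \bR^n$.
We give $L_p$ the spin structure defined by this trivialization.
For a disk $\varphi$, let $\kappa(\varphi)$ be the Chern number
of $\varphi^* TX_t$ relative to $\theta$.
If the boundary lies on $L_p$, then the Maslov index is $2 \kappa(\varphi)$.

The following lemma is the reason for our choice of $c$.

\begin{lem} \label{lm:frame}
Let $\varphi$ be an elementary family,
and let $v$ be the slope of $\ell_\varphi$.
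There are eventually holomorphic sections
$\xi_1, \dots, \xi_n, \eta$ of $\varphi^* TX_t$ over $D^2$ such that
$$
 \theta(\xi_j) \to e_j, \qquad \theta(\eta) \to v / \zeta
$$
in $C^1(\partial D^2)$.
The functions $\theta(\xi_j)$ and $\theta(\eta)$ are rational,
of degree bounded in terms of $\ell_\varphi$ and the degree of $g$.
\end{lem}

\begin{proof}
The data of $\varphi_p$ are eventually smooth in $p$,
and hence so is $\varphi_p$ by \eqref{eq:factorization}.
Keeping $t$ fixed, put $\xi_j = c_j \, \partial \varphi_p / \partial c_j$.
On $\partial D^2$ we have
$$
 \theta_i(\xi_j)
 = \delta_{ij}
   + c_j \frac{\partial}{\partial c_j}
     \log \left( g_i \frac{P_{e_i}}{P_0} \right).
$$
The polynomials appearing here have bounded semialgebraic coefficients,
and their limits do not vanish on $\partial D^2$.
So the second term tends to zero by Lemma \ref{lm:generic}.
Since the roots tend to $0$, we also have
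$\theta_i(\partial_\zeta \varphi) - g_i'/g_i \to v_i / \zeta$.
Now put
$\eta = \partial_\zeta \varphi - \sum_j (g_j'/g_j) \xi_j$.
\end{proof}

We call a rational disk {\em $\epsilon$-framed} if it has sections
as in Lemma \ref{lm:frame}, with the same bound on the degrees,
whose errors in $C^1(\partial D^2)$ are less than $\epsilon$.
This is a semialgebraic property.
Indeed, rational functions define through $\theta$
a holomorphic section of $\varphi^* TX_t$ outside a finite set,
which extends over $D^2$ if and only if it is bounded.

\begin{prop} \label{pr:bend}
Let $\ell$ be an atom.
Any elementary family $\varphi^0$ with $\ell_{\varphi^0} = \ell$
eventually satisfies $\kappa(\varphi^0) = 1$.
Moreover, there is eventually a disk $\varphi$
with boundary on $L_p$ and $\ell_\varphi = \ell$.
\end{prop}

Note that $\varphi^0$ exists, since an atom is one of the generators of $M$.
Let $v$ be the slope of $\ell$, and number the coordinates so that $v_1 \ne 0$.
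For a disk $\varphi$, let $S(\varphi)$ be
the sum of the roots of $P_{e_1}$ minus the sum of the roots of $P_0$.

For $C > 1$ and $d \ge \max_{m \in A} \ell(m)$,
let $\scG$ be the set of tuples $\gamma = (a_i, G_i, H_i)_{i=1}^n$,
where $C^{-1} \le |a_i| \le C$,
and $G_i$ and $H_i$ are polynomials of the form
$1 + \sum_{k=1}^d b_k \zeta^k$ with $\sum_k |b_k| \le 1/2$.
This set is compact, connected and semialgebraic.
Put $g_\gamma = (a_i G_i / H_i)_i$ and
$$
 \scN_p = \left\{ (\gamma, \varphi) \;\middle|\;
  \begin{array}{l}
   \gamma \in \scG, \ \varphi \text{ is a disk with }
   \ell_\varphi = \ell, \ g = g_\gamma, \ S(\varphi) = 0, \\
   \text{and all the roots of $\varphi$ have modulus at most } 1/2
  \end{array} \right\}.
$$
Replace $\varphi^0(\zeta)$ by $\varphi^0(\alpha + r \zeta)$,
where $\alpha = S(\varphi^0) / v_1 \to 0$ and $r$ is a small constant.
By \eqref{eq:lifting}, this changes neither $\ell$ nor $\kappa$.
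For large $C$ and $d$, the new family eventually lies in $\scN_p$.
The proof now has three steps.

\begin{step} \label{st:small}
For any $\epsilon > 0$, eventually every disk in $\scN_p$ is $\epsilon$-framed
and has all its roots in $\{ |\zeta| < \epsilon \}$.
Moreover, $\scN_p$ is eventually compact.
\end{step}

\begin{proof}
Any family in $\scN_p$ is bounded.
Since $\ell$ is an atom, its roots have a single limit $\alpha$
by Lemma \ref{lm:cut}.
The condition $S = 0$ gives $v_1 \alpha = 0$, so the family is elementary.
The first claim follows from Lemmas \ref{lm:frame} and \ref{lm:choice}.

Now fix $p$ and take a sequence in $\scN_p$.
We may assume that $\gamma$ and the $P_m$ converge.
Then the boundary values converge in $U_p$,
and the $h_m$ in \eqref{eq:factorization} converge on $D^2$
to functions without zeros.
If the limits of the $P_m$ have no common root,
then the sequence converges in $\scN_p$.
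Otherwise we cancel their greatest common divisor, of degree $j \ge 1$.
This gives a disk with affine function $\ell - j$,
with $g = g_\gamma$ for some $\gamma \in \scG$,
and with roots of modulus at most $1/2$.
There are only finitely many possible $j$,
and for each of them such disks eventually do not exist.
Indeed, they would otherwise form a bounded family by Lemma \ref{lm:choice}.
Then $\ell - j \in M$ by Lemma \ref{lm:cut},
which is impossible for an atom.
\end{proof}

\begin{step} \label{st:covering}
Eventually $\kappa = 1$ on $\scN_p$,
and $\scN_p \to \scG$ is a finite covering.
\end{step}

\begin{proof}
Fix $p$. Let $\scH$ be the space of maps $\varphi : D^2 \to X_t$
of H\"older class $C^{1/2}$, holomorphic in the interior,
with boundary in $U_p$ and $\ell_\varphi = \ell$.
This is a complex Banach manifold, whose tangent space at $\varphi$
consists of the holomorphic sections of $\varphi^* TX_t$ of class $C^{1/2}$
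\cite[Theorem 1.1]{Fo}.
Let $\Pi$ be the projection to the non-negative Fourier modes
on $\partial D^2$, which is bounded on $C^{1/2}$.
The function $\log (\zeta^{-v_i} P_{e_i} / P_0)$ has only negative modes,
and for $i = 1$ its coefficient of $\zeta^{-1}$ is $-S$.
Hence $\Psi = (\log g, S)$ is locally a holomorphic map on $\scH$,
with differential
$$
 d\Psi(\xi) = \bigl( \Pi \, \theta(\xi), \ - [\theta_1(\xi)]_{-1} \bigr),
$$
where $[\,\cdot\,]_{-1}$ denotes the coefficient of $\zeta^{-1}$.

Let $\varphi$ be a disk in $\scN_p$.
In a holomorphic frame of $\varphi^* TX_t$,
the operator $\Pi \, \theta$ is a Toeplitz operator,
and the determinant of its symbol has winding number $- \kappa$.
So $d\Psi$ is Fredholm of index $\kappa - 1$.
For holomorphic functions $f_1, \dots, f_n$ and $a \in \bC$,
Step \ref{st:small} gives
$$
 d\Psi \Bigl( \sum_j f_j \xi_j + a \eta \Bigr)
 = \bigl( (f_j)_j, \ - a v_1 \bigr)
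   + O \Bigl( \epsilon \bigl( |a| + \textstyle\sum_j \| f_j \| \bigr) \Bigr),
$$
with a constant depending only on $n$.
For small $\epsilon$, it follows that $d\Psi$ is surjective.

The roots are small, so $\scN_p$ is open in the set of solutions
$(\gamma, \varphi) \in \scG \times \scH$ of $g = g_\gamma$ and $S = 0$.
(These solutions extend across $\partial D^2$,
since $z \circ \varphi$ is rational.)
By the implicit function theorem, $\scN_p \to \scG$ is locally a projection,
whose fiber is a complex manifold of dimension $\kappa - 1$.
The fibers are compact,
and the holomorphic functions $\varphi \mapsto z_i(\varphi(\zeta))$,
$\zeta \in \partial D^2$, separate their points.
Hence the fibers are finite and $\kappa = 1$.
Thus $\scN_p \to \scG$ is a proper local homeomorphism.
\end{proof}

\begin{step}
Eventually $\scN_p$ contains a disk with boundary on $L_p$.
\end{step}

\begin{proof}
The covering $\scN_p \to \scG$ is surjective,
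since $\scN_p$ contains $\varphi^0$ and $\scG$ is connected.
It has a continuous section $\gamma \mapsto \varphi_\gamma$
over the compact convex subset
$\scG_1 = \{ a_1 = \dots = a_n = 1 \}$.
Send $\gamma$ to the tuple $(1, P_0^*, P_{e_i}^*)_i$
formed from the polynomials of $\varphi_\gamma$.
Since the roots are uniformly small,
this is a continuous map from $\scG_1$ to itself.
It has a fixed point by Brouwer's theorem,
and the corresponding disk satisfies \eqref{eq:Blaschke}.
\end{proof}

This proves Proposition \ref{pr:bend}. It remains to determine the signs.

\begin{prop} \label{pr:sign}
Let $\ell$ be an atom.
Eventually, every disk $\varphi$ with boundary on $L_p$ and $\ell_\varphi = \ell$
is Fredholm regular of Maslov index two,
and the evaluation at a boundary marked point
is an orientation-preserving local diffeomorphism to $L_p$.
\end{prop}

\begin{proof}
Parametrize the disk so that $0$ is a root and $1$ is the marked point.
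A family of such disks is elementary with $g'/g \to 0$
by Lemma \ref{lm:cut_Blaschke}.
Hence the matrix
$\Theta = (\theta(\partial_\zeta \varphi), \theta(\xi_2), \dots, \theta(\xi_n))$
converges in $C^1(\partial D^2)$ to
$$
 \Theta_0 = (v / \zeta, e_2, \dots, e_n).
$$
Since $\det \Theta_0$ has winding number $-1$, the holomorphic section
$\partial_\zeta \varphi \wedge \xi_2 \wedge \dots \wedge \xi_n$
has $\kappa - 1$ zeros.
By Proposition \ref{pr:bend}, it has none.
By Lemma \ref{lm:choice}, eventually all the disks under consideration
have a holomorphic frame $(\partial_\zeta \varphi, \xi_2, \dots, \xi_n)$
over $D^2$ with $\Theta$ as close to $\Theta_0$ as we wish.

In this frame, the linearized operator is the standard $\overline{\partial}$
on the trivial bundle,
with the boundary condition $\Theta^{-1}(\sqrt{-1} \bR^n)$
trivialized by $\Theta$.
The infinitesimal reparametrizations are the sections $(\chi, 0, \dots, 0)$,
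where $\chi \partial_\zeta$ is an infinitesimal automorphism of $D^2$.
For $\Theta = \Theta_0$, these are the data of the disk $(\zeta, 1, \dots, 1)$
in $\bC \times (\bCx)^{n-1}$ with boundary on $(S^1)^n$,
up to a constant change of the trivialization.
This disk is regular, and its evaluation map is an orientation-preserving
local diffeomorphism for the standard spin structure \cite{Cho1}.
Both properties persist for $\Theta$ close to $\Theta_0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:positivity}]
We may assume that $E \ge \ell(u)$ for all atoms $\ell$.
There are only finitely many integral affine functions $\ell \ge 0$ on $\Delta$
with $\ell(u) \le E$.
For each of them not in $M$, there is eventually no disk on $L_p$
with $\ell_\varphi = \ell$,
by Lemmas \ref{lm:choice} and \ref{lm:cut_Blaschke}.
Choose $p$ for which this holds, together with Lemma \ref{lm:model}
and Propositions \ref{pr:bend} and \ref{pr:sign} for all atoms.
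Let $J$ be the complex structure of $X_t$, carried to $X$ by Lemma \ref{lm:model}.
This gives the first statement.

A non-constant holomorphic sphere has $\ell_\beta \in \bZ_{>0}$.
So each non-constant component of a stable disk of area at most $E$
contributes a non-zero element of $M$.
If the total is an atom, then the stable disk is smooth.
Hence the compact space $\scMbar_1(\ell)$ consists of the disks
in Proposition \ref{pr:sign},
and it is non-empty by Proposition \ref{pr:bend}.
\end{proof}

\section{Leading terms of potential functions} \label{sc:potential}

Let $\Lambda_0$ be the Novikov ring of series $\sum a_i T^{E_i}$
with $a_i \in \bR$, $E_i \ge 0$ and $E_i \to \infty$.
We write $\frakv$ for its valuation,
and also for the least valuation of the entries of a vector or a matrix.

Let $L$ be a spin Lagrangian torus in a closed symplectic manifold,
and $J$ be a tame almost complex structure.
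Call $\beta \in H_2(X, L)$ {\em effective}
if it is a sum of classes of $J$-holomorphic disks and spheres.
We use the following results of \cite{FOOO}
and \cite[Theorem 1.1 and \S 13]{Fu}.
There are operations $\frakm_{k, \beta}$ on $H^*(L; \bR)$
of degree $2 - k - \mu(\beta)$, indexed by effective classes,
with these properties:
\begin{itemize}
 \item[(F1)] They satisfy the $A_\infty$-relations in each class $\beta$,
  and $1 \in H^0(L)$ is a strict unit.
  One has $\frakm_{0,0} = \frakm_{1,0} = 0$,
  and $\frakm_{2,0}$ is the cup product up to the usual sign.
 \item[(F2)] For $w \in H^1(L; \bR)$, one has the divisor axiom
  $$
   \sum_{j=0}^k \frakm_{k+1, \beta}(a_1, \dots, a_j, w, a_{j+1}, \dots, a_k)
   = \langle \partial \beta, w \rangle \, \frakm_{k, \beta}(a_1, \dots, a_k).
  $$
 \item[(F3)] If $\beta$ has Maslov index two,
  is not a sum of two non-zero effective classes,
  and has a regular moduli space,
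  then $\frakm_{0, \beta} = \deg(\ev) \cdot 1$.
\end{itemize}
For $x \in H^1(L; \bR)$, twisting by the local system $\rho = e^x$ gives
$$
 \frakm_k = \sum_\beta
  e^{\langle \partial \beta, x \rangle} T^{\omega(\beta)} \frakm_{k, \beta}.
$$
For $b \in H^{\mathrm{odd}}(L; \Lambda_0)$ with $\frakv(b) > 0$,
inserting copies of $b$ in all possible ways
gives another unital $A_\infty$-structure $\{ \frakm_k^b \}$.
One calls $b$ a {\em weak bounding cochain} if $\frakm_0^b \in \Lambda_0 \cdot 1$.
The coefficient is then the value of the {\em potential function},
and Floer cohomology is the cohomology of $\frakm_1^b$.
\begin{itemize}
 \item[(F4)] If $b$ is a weak bounding cochain and $\frakm_1^b = 0$,
  then any Hamiltonian image of $L$ which is transversal to $L$
  meets it in at least $2^n$ points
  (\cite[Theorem J]{FOOO}; see \cite{Cho3, FOOO_II} for local systems),
  and $L$ is heavy \cite[Theorem 1.6]{FOOO_S}.
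\end{itemize}

We now choose the fiber, following the idea of \cite{FOOO_I, JR}.
For $u \in \Delta$, arrange the values $\ell(u)$ of all the atoms
in increasing order.
Fix $u$ for which this sequence is lexicographically maximal;
such a point exists by compactness.
Let $\varrho$ be the radius of the largest Euclidean ball in $\Delta$.
Each atom has a non-zero integral slope $v_\ell$,
so its value at the center of this ball is at least $\varrho$.
Hence $\ell(u) \ge \varrho$ for all atoms.
In particular, Lemma \ref{lm:facets} gives
\begin{equation} \label{eq:interior}
 \ell_j(u) \ge \varrho, \qquad j = 1, \dots, q,
\end{equation}
and $u$ is an interior point.
Put $L = L(u)$ and identify $H^1(L; \bR)$ with $\bR^n$.

The subspaces
$$
 K_\lambda = \{ w \in \bR^n \mid
  \langle v_\ell, w \rangle = 0 \text{ for all atoms with } \ell(u) < \lambda \}
$$
decrease from $\bR^n$ to $0$.
Choose a basis $w_1, \dots, w_n$ and numbers
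$0 < \lambda_1 \le \dots \le \lambda_n$ such that
$K_\lambda$ is spanned by the $w_i$ with $\lambda_i \ge \lambda$.
We write $x = \sum x_i w_i$ and $\partial_i = \partial / \partial x_i$.
Take $J$ as in Theorem \ref{th:positivity} with $E = \lambda_n$, and put
$$
 W_\lambda(x) = \sum_{\ell \text{ atom}, \ \ell(u) = \lambda}
  n_\ell \, e^{\langle v_\ell, x \rangle}.
$$

\begin{lem} \label{lm:levels}
If $\beta$ is effective and $\langle \partial \beta, w_i \rangle \ne 0$,
then $\omega(\beta) \ge \lambda_i$.
If equality holds, then $\ell_\beta$ is an atom,
and $\beta$ is not a sum of two non-zero effective classes.
\end{lem}

\begin{proof}
Assume that $\omega(\beta) \le \lambda_i$.
Then $\ell_\beta \in M$ is a sum of atoms and a non-negative integer.
One of these atoms satisfies $\langle v_\ell, w_i \rangle \ne 0$,
and hence $\ell(u) \ge \lambda_i$.
So there are no other summands.
Effective summands of $\beta$ also give elements of $M$,
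which proves the last claim.
\end{proof}

\begin{lem} \label{lm:critical}
There is $x \in \bR^n$ such that $\partial_i W_{\lambda_i}(x) = 0$ for all $i$,
and the matrix $( \partial_i \partial_j W_{\lambda_i}(x) )_{i,j}$ is invertible.
\end{lem}

\begin{proof}
The function $W_\lambda$ does not depend on the $x_j$ with $\lambda_j > \lambda$.
Let $w \ne 0$ be a combination of the $w_i$ with $\lambda_i = \lambda$.
The numbers $\langle v_\ell, w \rangle$ for the atoms with $\ell(u) = \lambda$
are not all zero.
They take both signs, since otherwise a small displacement of $u$
in the direction $w$ or $-w$
would increase the sequence of values lexicographically.
Since $n_\ell > 0$, it follows that $W_\lambda$ is a proper function
of the variables $x_i$ with $\lambda_i = \lambda$,
with positive definite Hessian.
Minimize it in these variables, successively for increasing $\lambda$.
The resulting matrix is block triangular,
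with positive definite diagonal blocks.
\end{proof}

\section{Non-displaceable Lagrangian torus fibers} \label{sc:non-displaceable}

Fix $x$ as in Lemma \ref{lm:critical}.
Theorem \ref{th:main} will follow from:

\begin{prop} \label{pr:unobstructed}
There is a weak bounding cochain $b$ for $(L, e^x)$ with $\frakm_1^b = 0$.
\end{prop}

By Gromov compactness, we can choose $\delta > 0$ smaller than
all the positive numbers of the form
$\omega(\beta)$ or $\omega(\beta) - \lambda_i$ with $\beta$ effective.
For an odd element $b$ with $\frakv(b) \ge \delta$, put
$$
 F = \frakm_0^b, \qquad D = \frakm_1^b,
$$
and let $Q$ be the part of $F$ of positive degree.
We differentiate with respect to the local system, keeping $b$ fixed.
By Lemma \ref{lm:levels}, $\partial_i \frakm_k$ is divisible by $T^{\lambda_i}$,
so we can write
$$
 \partial_i F = T^{\lambda_i} R_i, \qquad \partial_i D = T^{\lambda_i} B_i.
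$$
Here $R_i$ is a power series in $b$ with coefficients in $\Lambda_0$,
and its differential with respect to $b$ is $B_i$.
Unitality and (F2) give
\begin{equation} \label{eq:divisor}
 D 1 = 0, \qquad D w_i = T^{\lambda_i} R_i.
\end{equation}
We divide the proof into three steps.

\setcounter{step}{0}
\begin{step} \label{st:leading}
Modulo $T^\delta$, we have $R_i \equiv 0$ and
$B_i \equiv \partial / \partial y_i$,
where $y_1, \dots, y_n$ is a basis of $H^1(L; \bR)$ independent of $b$,
and $\partial / \partial y_i$ are the odd derivations
of the exterior algebra $H^*(L; \bR)$ dual to this basis.
\end{step}

\begin{proof}
Only the classes $\beta$ with $\omega(\beta) = \lambda_i$ and
$\langle \partial \beta, w_i \rangle \ne 0$ contribute modulo $T^\delta$,
and they contribute without insertions of $b$.
By Lemma \ref{lm:levels}, Theorem \ref{th:positivity} and (F3),
$\frakm_{0, \beta}$ is a multiple of $1$ for these classes, and
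$R_i \equiv \partial_i W_{\lambda_i}(x) \cdot 1 = 0$.
Since $\beta$ is indecomposable,
the $A_\infty$-relation with two inputs in the class $\beta$
says that $\frakm_{1, \beta}$ is an odd derivation of the exterior algebra.
Hence so is $B_i$ modulo $T^\delta$.
By (F2), it sends $w_j$ to $\partial_i \partial_j W_{\lambda_i}(x) \cdot 1$,
and this matrix is invertible.
\end{proof}

\begin{step} \label{st:estimates}
Assume that $\frakv(R_i) \ge \nu_i \ge \delta$ for all $i$,
and put $N = \min_i (\lambda_i + \nu_i)$. Then
\begin{gather}
 \frakv(D) \ge N, \qquad \frakv(Q) \ge N + \delta, \label{eq:DQ} \\
 \frakv(B_i R_j + B_j R_i) \ge N + \delta - \min(\lambda_i, \lambda_j).
 \label{eq:closed}
\end{gather}
\end{step}

\begin{proof}
The $A_\infty$-relation with no inputs is $D F = 0$,
and it holds for all local systems.
Differentiating it once gives $B_i Q + D R_i = 0$.
An element of positive degree which is killed by all the
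$\partial / \partial y_i$ is zero.
Hence $\frakv(Q) = \min_i \frakv(B_i Q) \ge \frakv(D) + \delta$.

By the $A_\infty$-relation with two inputs and unitality,
$D$ satisfies the Leibniz rule for $\frakm_2^b$,
up to terms $\frakm_3^b$ with one input equal to $Q$.
The unit and the ordered products of the $w_i$ under $\frakm_2^b$
form a basis of $H^*(L; \Lambda_0)$.
So \eqref{eq:divisor} gives $\frakv(D) \ge \min(N, \frakv(Q))$.
These two inequalities imply \eqref{eq:DQ}.

Differentiating $D F = 0$ twice gives
$$
 T^{\lambda_i + \lambda_j} (B_i R_j + B_j R_i)
 = - (\partial_i \partial_j D) Q - D (\partial_i \partial_j F).
$$
Put $\lambda = \max(\lambda_i, \lambda_j)$.
By Lemma \ref{lm:levels}, $\partial_i \partial_j D$ is divisible by $T^\lambda$.
As in Step \ref{st:leading}, $\partial_i \partial_j F$
is a multiple of $1$ modulo $T^{\lambda + \delta}$.
So the right hand side has valuation at least $\lambda + N + \delta$,
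which proves \eqref{eq:closed}.
\end{proof}

\begin{step}
There is $b$ such that $R_i = 0$ for all $i$.
\end{step}

\begin{proof}
We construct a sequence of elements $b$, together with integer multiples
$\nu_1 \ge \dots \ge \nu_n \ge \delta$ of $\delta$
such that $\frakv(R_i) \ge \nu_i$.
Start with $b = 0$ and $\nu_i = \delta$.

At each stage, choose $k$ with $\lambda_k + \nu_k = N$.
For $i \le k$, let $\overline{R}_i$ be the reduction of
$T^{-\nu_k} R_i$ modulo $T^\delta$.
For $i, j \le k$, the right hand side of \eqref{eq:closed}
is at least $\nu_k + \delta$, so that
$$
 \frac{\partial \overline{R}_j}{\partial y_i}
 + \frac{\partial \overline{R}_i}{\partial y_j} = 0.
$$
It follows that there is an odd element $a$ with
$\partial a / \partial y_i \equiv \overline{R}_i$ for all $i \le k$.
Indeed, if $a$ solves the first $j - 1$ of these equations, then
$a + y_j (\overline{R}_j - \partial a / \partial y_j)$ solves the first $j$.
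Lift $a$ to $H^{\mathrm{odd}}(L; \Lambda_0)$,
and replace $b$ by $b - T^{\nu_k} a$.
This replaces each $R_i$ by
$R_i - T^{\nu_k} B_i a + O(T^{2 \nu_k})$.
Hence we can replace $(\nu_1, \dots, \nu_n)$ by the non-increasing sequence
$$
 (\nu_k + \delta, \dots, \nu_k + \delta, \nu_{k+1}, \dots, \nu_n).
$$

The sequence $(\nu_n, \dots, \nu_1)$ increases strictly
in the lexicographic order at each stage.
By the choice of $k$, its entries never exceed
$\nu_n + \lambda_n - \lambda_1 + \delta$.
So $\nu_n$ can stay constant only for finitely many stages,
and $\nu_n \to \infty$.
Each correction has valuation at least the current $\nu_n$.
Therefore the elements $b$ converge, and $R_i = 0$ in the limit.
\end{proof}

For this $b$, the $\nu_i$ in Step \ref{st:estimates}
can be taken arbitrarily large.
Then \eqref{eq:DQ} gives $Q = 0$ and $D = 0$,
and Proposition \ref{pr:unobstructed} is proved.

\begin{proof}[Proof of Theorem \ref{th:main}]
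An empty intersection is transversal,
so the bound $2^n$ implies non-displaceability.
If the $r_k$ are rational,
the theorem follows from Proposition \ref{pr:unobstructed} and (F4).

In general, approximate $(r_k)_k$ by rational vectors.
The corresponding polytopes have the same normal fan and converge to $\Delta$.
The inequality \eqref{eq:interior} is invariant under scaling,
so a subsequence of the points constructed above
converges to a point $u \in \Int \Delta$.
The corresponding forms and tori converge smoothly to $\omega$ and $L(u)$.
Suppose that a Hamiltonian function moves $L(u)$ to a torus
meeting it transversally in fewer than $2^n$ points.
Then the same function does this for nearby forms and tori,
which is a contradiction.
\end{proof}

\section{Examples} \label{sc:examples}

\begin{expl}
Assume that $X_0$ has a small toric resolution.
Then any $v \in \bZ^n$ is a non-negative integral combination
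of the normals $v_j$ to the facets through one vertex of $\Delta$.
By evaluating at this vertex, one sees that
any integral affine function $\ell \ge 0$ on $\Delta$
is a sum of the $\ell_j$ and a non-negative integer.
Hence the atoms are exactly $\ell_1, \dots, \ell_q$,
and $u$ is read off from $\Delta$.
For the Gelfand-Cetlin polytope,
the atoms correspond to the terms of the potential function in \cite{NNU1}.
\end{expl}

\begin{expl}
Consider the quadrics $Z_0 Z_2 - Z_1^2 = t Z_3^2$,
where the coordinates have weights $(0,0)$, $(1,0)$, $(2,0)$ and $(0,1)$.
The facets are defined by $u_1$, $u_2$ and $2 - u_1 - 2 u_2$.
The two elementary families
$$
 \varphi(\zeta) = [\, \zeta : c_1 (\zeta - \alpha)
   : c_1^2 (\zeta - 2 \alpha) : c_2 \,],
 \qquad \alpha = \pm \sqrt{-t} \; c_2 / c_1,
$$
run into the vertex of the quadric cone as $t \to 0$.
They give a fourth atom $1 - u_2$,
in agreement with the term with coefficient two found in \cite{FOOO_S2}.
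Our construction selects $u = (1/2, 1/2)$.
\end{expl}

\begin{expl}
Normality cannot be dropped from the statement on Floer cohomology.
A smooth plane cubic degenerates to the cuspidal cubic,
which is a non-normal toric curve.
The fibers $L(u)$ are contractible circles in a two-torus,
and their Floer cohomology is torsion.
\end{expl}

\begin{proof}[Proof of Corollary \ref{cr:examples}]
Cohomologous K\"ahler forms are symplectomorphic.
A large power of a relatively ample line bundle
on a family with normal toric central fiber
gives an embedding as in Definition \ref{df:degeneration}
after shrinking the base.
So it suffices to find such a family, on which the K\"ahler class extends
to a positive combination of relatively ample classes.

For Schubert varieties, this is a theorem of Caldero \cite{Cal}.
Alexeev and Brion \cite[Theorem 3.2]{AB} degenerate
any polarized spherical variety to a normal toric variety,
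equivariantly for a maximal torus of $G$.
Taking invariants of a subtorus commutes with restriction to the fibers,
and preserves flatness and the property of being a normal toric variety.
This proves the second and the third statements.

Now let $X$ be a smooth projective spherical variety
with any K\"ahler form $\omega$.
Since $H^2(X; \bR)$ is spanned by divisors, we can write
$[\omega] = \sum_{k=1}^s r_k c_1(\scL_k)$,
where the $\scL_k$ are ample and $G$-linearized,
and the $r_k$ are positive and linearly independent over $\bQ$.
The spectrum of the ring
$\bigoplus_{a \in \bZ_{\ge 0}^s}
 H^0(X, \scL_1^{a_1} \otimes \dots \otimes \scL_s^{a_s})$
is an affine spherical variety for $G \times (\bCx)^s$.
By \cite[Propositions 2.2 and 2.3]{AB},
it has a $(\bCx)^s$-equivariant flat degeneration over $\bC$
to a normal affine toric variety.

For $a \in \bQ_{>0}^s$, the GIT quotient of the total space
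by $(\bCx)^s$ at $a$ is a degeneration of $X$ to a normal toric variety,
with a relatively ample class extending $\sum a_k c_1(\scL_k)$.
The positive orthant is divided into finitely many rational polyhedral cones,
on the interior of each of which this quotient is independent of $a$ \cite{Th}.
The vector $(r_k)_k$ lies on no rational hyperplane,
so it is in the interior of one of these cones.
It is therefore a positive combination of rational points of this interior,
as required.
\end{proof}

\end{document}
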